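\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\S{\mathbb S}
\def\eps{\varepsilon}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}

\title{A B\'ezout theorem for exponential polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the transcendental B\'ezout theorem, which fails for general entire functions, holds for exponential polynomials in any number of variables. A system of $n$ exponential polynomials of orders $\rho_1,\dots,\rho_n$ on $\C^n$, with arbitrary complex polynomials as coefficients and exponents, has $O(r^{\rho_1+\dots+\rho_n})$ isolated zeros in the ball of radius $r$. The bound extends to components of every dimension, to iterated exponentials, and to functions such as those of Airy and Bessel. For systems of order at most $\rho$ we also show that the number of isolated zeros is $cr^{\rho n}+o(r^{\rho n})$, and we compute their limit distribution. No genericity is assumed.
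\end{abstract}
\maketitle

\section{Introduction}

B\'ezout's theorem bounds the number of isolated solutions of a polynomial system by the product of the degrees. For an entire function, the natural substitute for the degree is the logarithm of the maximum modulus. In one variable Jensen's formula justifies this substitution. In two variables it fails: Cornalba and Shiffman \cite{CS} found pairs of entire functions of order zero whose number of isolated common zeros grows as fast as one wishes.

An \emph{exponential polynomial of order at most $\rho$} is a finite sum $\sum p_je^{q_j}$, where $p_j,q_j\in\C[z_1,\dots,z_n]$ and $\deg q_j\le\rho$. Two questions arise for a system of such functions:
\begin{enumerate}
\item Does the B\'ezout estimate hold? In particular, does every system of order one have $O(r^n)$ isolated zeros in the ball $B_r$?
\item Do the isolated zeros have a density?
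\end{enumerate}
For $n=1$ both answers are classical \cite{Po,St}. In several variables the difficulty comes from degenerate systems. One equation can be extremely small along a long piece of the curve defined by the others, and how small it is may depend on Diophantine properties of the coefficients. Table \ref{table} lists some ways in which this difficulty has been avoided.

\begin{table}[h]
\caption{Counting isolated zeros in $B_r$ for systems of order one.}\label{table}
\small
\begin{tabular}{|c|c|c|c|}
\hline
Source&Functions&Restriction&Conclusion\\ \hline
\cite{BPPSS}&exponential type&coarse count&$O(r^{2n-1})$\\ \hline
\cite{Kh}&exponential sums&real frequencies&$O(r^n)$\\ \hline
\cite{Ka81,Ka24}&exponential sums&nondegenerate or generic&density\\ \hline
\cite{Ka23}&exponential type&average over systems&density\\ \hline
This paper&exponential polynomials&none&$O(r^n)$ and density\\ \hline
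\end{tabular}
\end{table}

We answer both questions affirmatively, the first one for a larger class of functions. Say that an entire function $g(t)$ has \emph{rank} $\rho\ge1$ if it solves an equation
\[
y^{(d)}=a_1(t)y^{(d-1)}+\dots+a_d(t)y,\qquad a_i\in\C(t),\quad a_i(t)=O(|t|^{i(\rho-1)})\ \text{ as }t\to\infty .
\]
The exponential and the Bessel functions $J_k$, $k\in\Z$, have rank $1$; Airy's function has rank $3/2$; the error function has rank $2$. An \emph{expression} is built from polynomials by sums, products and substitutions $v\mapsto g(v)$, with $g$ of some rank $\rho(g)$. Its \emph{shape} is what remains when we keep only the degrees of the polynomials and forget their coefficients. The role of the degree of an expression $f$ is played by
\[
K_f(r)=1+\sum_{g(v)}\ \sup_{B_{4r}}|v|^{\rho(g)},
\]
where the sum runs over all substitutions in $f$. For an exponential polynomial of order at most $\rho$ we have $K_f(r)=O(1+r^\rho)$.

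\begin{theorem}[Main]\label{th:main}
Let $f_1,\dots,f_l$ be expressions on $\C^n$ and let $r>0$. Order them so that $K_{f_1}(r)\ge\dots\ge K_{f_l}(r)$. For $k\le\min(l,n)$, let $Z_k$ be the union of the irreducible components of codimension $k$ of their common zero set. Then
\[
\vol_{2n-2k}(Z_k\cap B_r)\le C\,r^{2n-2k}\,K_{f_1}(r)\cdots K_{f_k}(r),
\]
where $C$ depends only on the shapes. If $k=l=n$, the zeros may be counted with multiplicity.

In particular, $n$ exponential polynomials of orders at most $\rho_1,\dots,\rho_n$ have $O(r^{\rho_1+\dots+\rho_n})$ isolated common zeros in $B_r$ as $r\to\infty$.
\end{theorem}

To state the second result, let $f_1,\dots,f_n$ be exponential polynomials of order at most $\rho$, where $\rho\ge1$ is an integer. We may assume that the exponents vanish at $0$. Let $q=(q_1,\dots,q_m)$ be a basis of the additive group they generate, and let $Q$ be the homogeneous part of $q$ of degree $\rho$. Then $f_i=F_i(z,e^{q(z)})$ for regular functions $F_i$ on $\C^n\times T$, where $T=(\C^*)^m$.

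For generic $z$, the components of codimension $n$ of $\{F(z,\cdot)=0\}$, with their multiplicities, form a cycle in $T$. Let $\Sigma\subseteq\R^m$ be its tropical fan (see Section \ref{sec:cycles}). Each maximal cone $\sigma$ has a multiplicity $m_\sigma$. Let $\nu_\sigma$ be an $n\times m$ matrix whose rows form a basis of $\sigma^\perp\cap\Z^m$. For $\xi\in\R^m$ define a measure on $\C^n$ by
\begin{equation}\label{eq:mu}
\mu_\xi(\chi)=\sum_\sigma\frac{m_\sigma}{(2\pi)^n}\int_{\R^n}\sum_u\chi(u)\,dy .
\end{equation}
The inner sum is over the regular solutions $u$ of $\nu_\sigma(Q(u)+\xi)=iy$ such that $\Real Q(u)+\xi\in\sigma$.

\begin{theorem}\label{th:density}
As $\xi\to0$ outside a suitable null set, $\mu_\xi$ converges weakly to a measure $\mu$. For every continuous $\chi$ with compact support,
\[
\lim_{R\to\infty}R^{-\rho n}\sum_{z}\mult(z)\,\chi(z/R)=\mu(\chi),
\]
where $z$ runs over the isolated zeros of $f_1,\dots,f_n$. In particular, their number in $B_R$ is $\mu(B_1)R^{\rho n}+o(R^{\rho n})$.
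\end{theorem}

The measure $\mu$ can vanish, as it does when some equation has order less than $\rho$. We give no explicit value for $C$ and no rate of convergence.

Neither proof needs a lower bound for an exponential polynomial along a curve. For Theorem \ref{th:main}, we follow the argument of one equation along the curve defined by the others, and bound its variation on each small ball. For Theorem \ref{th:density}, we multiply the exponentials by constants and show that few zeros are gained or lost as these constants move.

\subsection{Previous works and historical remarks}
For general entire maps, B\'ezout estimates are known for almost every value \cite{Ca} and under lower bounds on the Jacobian \cite{LT}. Buhovsky, I. Polterovich, L. Polterovich, Shelukhin and Stojisavljevi\'c \cite{BPPSS} bound a coarse count, in which all zeros in one component of a sublevel set are counted once.

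Question (1) belongs to the study of ideals of exponential polynomials by Berenstein, Taylor and Yger \cite{BTY,BY86,BY95}, whose results mainly concern two variables or special frequencies. Khovanskii's theory \cite{Kh} gives the right exponent for real frequencies. For complex frequencies, applying it to each unit cube gives $O(r^{2n})$. The closest work to Theorem \ref{th:density} is that of Kazarnovskii \cite{Ka81,Ka23,Ka24}, who obtained densities for nondegenerate systems, averaged densities, and a weak density defined through tropicalization. We know of no earlier proof of either theorem for arbitrary exponential polynomials in any number of variables.

Several of our tools are old. Counting zeros by the variation of the argument goes back, in this setting, to \cite{Vo,KY}. Averaging over a torus is central to the work of Kazarnovskii. Gallinaro \cite{Ga} combines tropical geometry with density in a torus to produce zeros of exponential sums. The use of weights of Chow forms to describe degenerations comes from \cite{KSZ}, and Lemma \ref{lem:trop} is a variant of the limit theorems of \cite{Ba,DHL}.

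\section{Technical background}

\subsection{Tame functions}
By \emph{subanalytic} we mean globally subanalytic, that is, definable from polynomials and from restrictions of real analytic functions to compact boxes. We use the following finiteness theorem \cite{DM}: \emph{the number of isolated points of the members of a subanalytic family of sets is bounded.}

\begin{definition}
Let $\mathcal F$ be a subanalytic family of holomorphic functions on $B_1$, and let $K\ge1$. A holomorphic function $f$ on $B_3$ is \emph{$K$-tame} (for $\mathcal F$) if $\zeta\mapsto f(b+\zeta/K)$ belongs to $\mathcal F$ for every $b\in B_2$.
\end{definition}

After a fixed enlargement of $\mathcal F$, a $K$-tame function is $K'$-tame for all $K'\ge K$. In the same sense, tameness is preserved by products, by linear combinations of a fixed number of functions, and by restriction to affine subspaces or to smaller rescaled balls.

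\subsection{Analytic sets}
We use four standard facts; see \cite{Ch}.
\begin{itemize}
\item (Wirtinger) The volume of an analytic set of pure dimension $p$ is the sum of the volumes, with multiplicity, of its projections to the coordinate $p$-planes.
\item (Lelong) Its volume in a ball of radius $r$ centered on it is at least $\pi^pr^{2p}/p!$.
\item Isolated intersections of positive cycles of complementary dimensions, counted with multiplicity, vary continuously with the cycles.
\item (Sard) Let $\delta:X\to T$ be holomorphic, with $\dim X\le m$. Outside a countable union of submanifolds of complex dimension less than $m$, the fibers of $\delta$ contain only points where $\delta$ is a local isomorphism.
\end{itemize}
The exceptional set in the last statement meets the compact torus $\S=(S^1)^m$ in a null set for its Haar probability measure $d\theta$.

For a holomorphic $p$-form $\omega$, we write $|\omega|^2$ for the associated positive $(p,p)$-form, normalized so that $|dz_1\wedge\dots\wedge dz_p|^2$ is Lebesgue measure. Put $\Log w=(\log|w_j|)_j$. Let $X\subseteq\C^n\times T$ be algebraic of pure dimension $|I|+|L|$, where $I$ and $L$ are sets of indices. The projection to $(u_I,w_L)$ has degree at most $\deg X$, so
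\begin{equation}\label{eq:proj}
\int_{X\cap\{u\in A,\ \Log w\in A'\}}|du_I\wedge d\log w_L|^2\le C\vol(A_I)\vol(A'_L).
\end{equation}
Here $A_I$ and $A'_L$ are coordinate projections.

\subsection{Cycles in the torus}\label{sec:cycles}
Effective cycles of fixed dimension $p$ and fixed degree in $\P^m\supseteq T$ are parametrized by their Chow forms. These make up a projective variety $\mathcal C$, on which $T$ acts \cite{GKZ}. Convergence in $\mathcal C$ implies convergence of supports and of integration currents.

The integral of a fixed smooth form is H\"older continuous on $\mathcal C$. Indeed, near a given cycle we can write the form as a combination, with smooth coefficients, of volume forms pulled back by linear projections whose centers miss the cycle. The fibers of these projections are read from the linear factors of specializations of the Chow form, and such factors are H\"older continuous.

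Choose homogeneous coordinates on which $T$ acts by characters $\alpha\in\Z^m$, the \emph{weights}. For $\gamma\in\mathcal C$, let $\|\gamma\|_\alpha$ be the largest modulus of a coordinate of weight $\alpha$, divided by the largest modulus of any coordinate. Let $\Lambda(\gamma)$ be the lattice generated by the differences of the weights with $\|\gamma\|_\alpha\ne0$. Then $\gamma$ is fixed by every element of $T$ on which $\Lambda(\gamma)$ is trivial. The same notation applies to pairs of cycles, through the Segre embedding.

A cycle $W$ of dimension $p$ in $T$ has a \emph{tropical fan} $\Sigma=\lim_{K\to\infty}K^{-1}\Log W$, a rational fan of dimension $p$ \cite{MS}. It is cut out by a \emph{tropical basis}: finitely many polynomials vanishing on $W$, such that $v\in\Sigma$ exactly when, for each of them, the maximum of $\alpha\cdot v$ over its exponents is attained at least twice.

For a maximal cone $\sigma$, take monomial coordinates $w=(w',w'')$ with $w'=w^{\nu_\sigma}$. The multiplicity $m_\sigma$ is the number of cosets of $T_\sigma=\{w'=1\}$ in the initial degeneration of $W$ along $\sigma$. Equivalently, for large $K$, it is the degree of the projection to $w''$ of the part of $W$ where $K^{-1}\Log w$ is near a given generic point of $\sigma$.

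\section{A B\'ezout inequality for tame functions}

The following result is our main tool. Adding up local bounds would give $K^{2n}$ isolated zeros for $K$-tame functions; the correct bound is the square root of this.

\begin{theorem}\label{th:tame}
Let $f_i$ be $K_i$-tame for $1\le i\le l$, where $K_1\ge\dots\ge K_l$. Then
\[
\vol_{2n-2k}(Z_k\cap B_1)\le CK_1\cdots K_k,
\]
where $C$ depends only on $n$, $l$ and $\mathcal F$. If $l=n$, each isolated zero in $B_1$ has multiplicity at most $C$.
\end{theorem}

\begin{proof}
A zero of multiplicity $e$ splits into $e$ isolated solutions of $f=c$ for small generic $c$. So the last claim follows from the finiteness theorem.

We first reduce to $l=k$. On each component of $Z_k$ choose a point lying on no other component of the zero set. By Krull's theorem, the ideal $(f_i,\dots,f_l)$ has height at least $k-i+1$ at that point. For $i=k,\dots,1$ in turn, let $g_i$ be a generic linear combination of $f_i,\dots,f_l$. Then the $g_i$ form a regular sequence at each of the countably many chosen points. Hence each component of $Z_k$ is a component of $\{g_1=\dots=g_k=0\}$, and $g_i$ is $K_i$-tame.

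We now use induction on $k$, the case $k=0$ being trivial. By covering and rescaling, $B_1$ can be replaced in the statement by any compact subset of $B_2$. Almost every slice in Wirtinger's formula meets $Z_k$ only at isolated zeros of the restricted system. It therefore suffices to treat $n=k$.

Put $K=K_1$. Let $Y$ be the union of the one-dimensional components of $\{f_2=\dots=f_n=0\}$ on which $f_1\not\equiv0$. All isolated zeros of the system lie on $Y$. By induction,
\[
A:=\operatorname{area}(Y\cap B_{3/2})\le CK_2\cdots K_n .
\]
Fix a smooth $\chi\ge0$, equal to $1$ on $B_1$ and supported in $B_{5/4}$. Stokes' theorem on the normalization of $Y$ gives
\begin{equation}\label{eq:arg}
2\pi\sum_{y}\chi(y)\operatorname{ord}_y f_1=-\int_Y d\chi\wedge d\arg f_1 .
\end{equation}

Choose a maximal $1/(4K)$-separated subset of $Y\cap B_{5/4}$. By Lelong's inequality it has at most $CK^2A$ points. The balls of radius $1/(4K)$ around them cover $Y\cap B_{5/4}$. Let $B$ be one of these balls and let $x$ be a real coordinate of $\C^n$. By the area formula,
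\[
\int_{Y\cap B}|dx\wedge d\arg f_1|\le\int_{x(B)}\int_0^{2\pi}M(x_0,\varphi)\,d\varphi\,dx_0,
\]
where $M(x_0,\varphi)$ is the number of isolated points of
\[
\{z\in B:\ f_2=\dots=f_n=0,\ x=x_0,\ f_1\in e^{i\varphi}\R_{>0}\}.
\]
Here we have discarded the discrete set where $Y$ meets other components. After rescaling $B$, these sets belong to a fixed subanalytic family. Thus $M\le C$, and the integral is at most $C/K$. Summing over the balls, the right side of \eqref{eq:arg} is at most $CKA$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

Rescaling does not change shapes, so we may assume $r=1$. By Theorem \ref{th:tame}, it is enough to show that an expression $f$ is $K$-tame for $K\ge K_f(1)$, with a family depending only on its shape. This is clear for polynomials, and it passes to sums and products.

Let $f=g(v)$, where $g$ has rank $\rho$ and the claim is known for $v$. Put $M=\sup_{B_4}|v|$, which we may assume positive. For $b\in B_2$, let $t=v(b)$ and $h=M/K$. Cauchy's estimate gives $|v(b+\zeta/K)-t|\le h$ on $B_1$. Since $K\ge1+M^\rho$,
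\[
h\le1,\qquad h\le C(1+|t|)^{1-\rho}.
\]
It suffices to show that, for all such $t$ and $h$, the functions $y(s)=g(t+hs)$ on $|s|\le1$ lie in one subanalytic family.

For bounded $t$ this is immediate. For large $t$, the function $y$ solves a linear equation with coefficients $h^ia_i(t+hs)$. These are rational functions of bounded degree, uniformly bounded on $|s|\le4$. Normalize their denominators to take the value $1$ at $0$. Their coefficients then lie in a compact set on which no denominator vanishes in $|s|<4$. The solutions with standard initial conditions at $0$ are holomorphic in $s$ and in the coefficients, near the product of $\{|s|\le1\}$ with this compact set. Hence they form a subanalytic family, and so do their linear combinations. \qed

\section{A family of homotopies}

We prove Theorem \ref{th:density} by induction on $n$, so we need a class of systems that is closed under slicing. We work in the variable $u=z/R$ and put $K=R^\rho$.

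\begin{definition}
\emph{Admissible data} consist of:
\begin{itemize}
\item polynomials $q=(q_1,\dots,q_m)$ in $(u,R)\in\C^{n+1}$ with $q=KQ(u)+O(K/R)$, such that $d_u(\beta\cdot q)$ has positive degree in $R$ for every nonzero $\beta\in\Z^m$;
\item an algebraic set $\mathcal V\subseteq\C^{n+1}\times T$ of pure codimension $n$, possibly empty, whose components dominate $\C^{n+1}$;
\item an algebraic set $\mathcal V^-\subseteq\C^{n+1}\times T$ of codimension greater than $n$.
\end{itemize}
\end{definition}

Let $V,V^-$ be the fibers over a large real $R$, and let $W_u,W_u^-$ be the fibers over $(u,R)$. Put $E(u)=e^{q(u,R)}$. A \emph{solution} for the parameter $a\in T$ is a point $u$ with $aE(u)\in W_u$. Solutions correspond to points of the fiber over $a$ of
\[
\delta:V\to T,\qquad \delta(u,w)=w/E(u).
\]
The multiplicity of an isolated solution is the local degree of $\delta$. A solution is \emph{$\eps$-close to $\mathcal V^-$} if $|w/(aE(u))-1|<\eps$ for some $w\in W_u^-$. Summing over isolated solutions, we define
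\[
N_a(\chi)=\sum_u\mult(u)\chi(u),\qquad \overline N_x(\chi)=\int_\S N_{\theta e^x}(\chi)\,d\theta\quad(x\in\R^m).
\]

From now on $u$ stays in a fixed large ball, and constants do not depend on $R$. For $1\le s\le CK$, a \emph{test function of size $s$} is a smooth $0\le\chi\le1$, supported in a ball of radius $s/K$, with $|\nabla\chi|\le CK/s$.

\begin{lemma}\label{lem:count}
For every $a\in T$, a ball of radius $s/K$ contains at most $Cs^n$ isolated solutions, counted with multiplicity. The constant is independent of $a$, and depends on $V$ only through its degree.
\end{lemma}

\begin{proof}
After a small generic change of $a$ the solutions are simple. The polynomials $q(u_0+\zeta/K)-q(u_0)$ have bounded coefficients. So, when the ball is rescaled to $B_1$, the equations of $V$ evaluated at $(u,aE(u))$ are $s$-tame for a fixed family. Apply Theorem \ref{th:tame}.
\end{proof}

\subsection{The solution curve}\label{sec:curve}
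Fix $a$ and an index $j$. Let $a(t)$ be obtained by multiplying $a_j$ by $t$. The set
\[
X=\{(u,t)\in\C^n\times\C^*:\ a(t)E(u)\in W_u\}
\]
is isomorphic to the subset of $V$ cut out by the $m-1$ equations $\delta_i=a_i$, $i\ne j$. Let $Y$ be the sum, with intersection multiplicities, of its one-dimensional components on which $t$ is not constant. The equations of $X$ are polynomial in $t$, so $Y$ extends to a curve in $\C^n\times\P^1$. By Lemma \ref{lem:count} with $s=1$, its multiplicities are bounded.

We measure $Y$ by slicing:
\begin{equation}\label{eq:slice}
\int_Y\sum_k|du_k|^2=\sum_k\int_\C\#\bigl(Y\cap\{u_k=b\}\bigr)\,|db|^2 .
\end{equation}
Put $V^b=V\cap\{u_k=b\}$. Discard the components of $V^b$ that are invariant under the $j$-th factor of $T$, and let $\widetilde V^b$ be the closure of the orbit of the others under that factor. For generic $b$, the set $\widetilde V^b\subseteq\C^{n-1}\times T$ has pure codimension $n-1$ and bounded degree.

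For almost every $b$, the points counted in \eqref{eq:slice} are isolated in $X\cap\{u_k=b\}$. Replace $a$ by a nearby generic $a'$. These points split into simple points $(u,t)$, and by Sard's theorem each such $u$ is an isolated solution for $\widetilde V^b$. Boundedly many values of $t$ give the same $u$. Moreover, if $|t-1|<\eps$, then $u$ is $\eps$-close to $V^b$.

In particular, Lemma \ref{lem:count} in dimension $n-1$ (trivial in dimension $0$) bounds \eqref{eq:slice}, over a ball of radius $s/K$, by $C(s/K)^2s^{n-1}$. We write $A_\eps$ for the integral \eqref{eq:slice} over the part of $Y$ where $u$ is in our fixed ball and $|t-1|<\eps$.

\subsection{Following the solutions}
Let $\chi$ be a test function of size $s$. Let $h(t)$ be the sum of $\chi(u)$, with multiplicities, over the fiber of $Y$ above $t$. The function $h$ is continuous, and smooth outside a finite set.

\begin{lemma}\label{lem:follow}
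\begin{enumerate}
\item $N_{a(t)}(\chi)\le h(t)$, with equality for all but countably many $t$.
\item $\int_\C|\nabla h|^2\le Cs^{2n-1}$.
\item If $\chi$ does not depend on $R$ and $0<\eps<1/4$, then $h(1)$ differs from the mean of $h$ on $|t-1|=\eps$ by at most $C(KA_{2\eps}+K^{n-1})$, with $C$ independent of $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near an isolated solution, $X$ is the support of $Y$, and the two multiplicities agree. Conversely, a point of $Y$ with $t\in\C^*$ is an isolated solution unless it lies on another component of $X$. This proves (1).

For almost every $t$, the sum defining $h$ has at most $Cs^n$ terms. By Cauchy--Schwarz and conformal invariance of the Dirichlet integral,
\[
\int_\C|\nabla h|^2\le Cs^n\int_Y|d\chi|^2\le Cs^n\,(K/s)^2\,(s/K)^2s^{n-1}.
\]
This is (2).

Integrating along the rays from $1$, we bound the difference in (3) by
\[
\frac1{2\pi}\int_{Y\cap\{|t-1|<\eps\}}|d\chi\wedge d\arg(t-1)| .
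\]
As in the proof of Theorem \ref{th:tame}, a ball of radius $1/K$ in $u$ contributes at most $C/K$. To count the balls needed, apply Lelong's inequality in the coordinates $(Ku,(t-1)/\eps)$. In these coordinates the part of $Y$ with $|t-1|<2\eps$ has area at most $K^2A_{2\eps}+CK^n$. So $C(K^2A_{2\eps}+K^n)$ balls suffice, and (3) follows.
\end{proof}

The means of $h$ on the circles $|t|=e^x$ and $|t|=e^{x'}$ differ by at most $|x-x'|^{1/2}\|\nabla h\|_{L^2}$. Moving one coordinate at a time, we obtain
\begin{equation}\label{eq:holder}
|\overline N_x(\chi)-\overline N_{x'}(\chi)|\le Cs^{n-1/2}|x-x'|^{1/2},\qquad x,x'\in\R^m .
\end{equation}

\section{The average number of solutions}

We may assume $\mathcal V\ne\emptyset$. Put $p=m-n$. Enlarging $\mathcal V^-$, we may also assume that its generic fiber is empty or has pure dimension $p-1$.

Outside the zero set of a nonzero polynomial $P(u,R)$, the fibers $W_u$ are reduced cycles with the same tropical fan $\Sigma$, and the Chow forms of $W_u$ and $W^-_u$ are given by vectors of polynomials in $(u,R)$. Fix a tropical basis of the generic fiber with coefficients in $\C[u,R]$. Define $\mu_\xi$ by \eqref{eq:mu}.

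A \emph{frame} is a list $\alpha_0,\dots,\alpha_n$ of weights of the Chow variety $\mathcal C$ containing $W_u$, such that the functions $(\alpha_i-\alpha_0)\cdot Q$ have a Jacobian that is not identically zero.

Consider $P$, these Jacobians, the nonzero Chow coordinates, and the nonzero coefficients of the tropical basis. Let $U\subseteq\C^n$ be the Zariski open set where none of their leading coefficients in $R$ vanishes. On compact subsets of $U$, each of these polynomials has the form
\begin{equation}\label{eq:coeff}
R^d\bigl(c(u)+O(1/R)\bigr),\qquad c(u)\neq0 .
\end{equation}

\subsection{An integral formula}
Let $J=\bigwedge_j(d\log w_j-dq_j)$. Changing variables by $\delta$ gives
\begin{equation}\label{eq:integral}
\int_{\R^m}\psi(x)\overline N_x(\chi)\,dx=(2\pi)^{-m}\int_V\chi(u)\,\psi(\Log w-\Real q)\,|J|^2 .
\end{equation}
Write $J=\pm K^n\,du_1\wedge\dots\wedge du_n\wedge\omega_u+J'$, where $\omega_u$ is the invariant $p$-form on $T$ given by
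\[
\omega_u(X_1,\dots,X_p)=\det\bigl(dQ(u),X_1,\dots,X_p\bigr).
\]
The form $J'$ is a combination of forms $du_I\wedge d\log w_L$. Its coefficients are $O(K^{|I|})$ when $|I|<n$, and $O(K^n/R)$ when $|I|=n$. On a region where $u$ lies in a ball of radius $s/K$ and $|\Log\delta|\le Cs$, inequality \eqref{eq:proj} therefore yields
\begin{equation}\label{eq:error}
\int|J|^2\le Cs^{m+n},\qquad \int|J'|^2\le Cs^{m+n}(s^{-1}+R^{-2})\le Cs^{m+n-1/\rho}.
\end{equation}

\subsection{The limit of the averages}

\begin{lemma}\label{lem:trop}
For $u\in U$ and $\psi\in C_c(\R^m)$,
\[
\lim_{R\to\infty}\frac1{(2\pi K)^p}\int_{W_u}\psi(K^{-1}\Log w)\,|\omega_u|^2=\sum_\sigma m_\sigma\,|\det(\nu_\sigma dQ(u))|^2\int_\sigma\psi ,
\]
where Lebesgue measure on $\sigma$ is normalized by the integer lattice.
\end{lemma}

\begin{proof}
Refine $\Sigma$ so that the weights are ordered in the same way throughout the interior of each maximal cone. By \eqref{eq:coeff} applied to the tropical basis, all limit points of $K^{-1}\Log W_u$ lie in $\Sigma$. By \eqref{eq:proj}, an $\eta$-neighborhood of the lower-dimensional cones contributes $O(\eta)$. So we may assume that $\psi$ is supported near an interior point of a maximal cone $\sigma$.

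For $w$ in this region, \eqref{eq:coeff} shows that every limit $\gamma$ of the cycles $w^{-1}W_u$ has $\Lambda(\gamma)\subseteq\sigma^\perp$. Hence $\gamma\cap T$ is a union of cosets of $T_\sigma$. The form $\omega_u\mp\det(\nu_\sigma dQ(u))\,d\log w''$, with the appropriate sign, vanishes on such cosets. Its squared norm therefore has integral $o(1)$ over each unit ball of $W_u$ in the region, uniformly. By \eqref{eq:proj} and Lelong's inequality, $O(K^p)$ unit balls cover the region. Thus we may replace $|\omega_u|^2$ by $|\det(\nu_\sigma dQ(u))|^2|d\log w''|^2$.

It remains to see that the projection to $w''$ has degree $m_\sigma$ there. Keep $K$ fixed, and move the parameter of $W_u$ from $R$ down to a large constant $R_0$. The logarithms of the coefficients of the tropical basis remain $o(K)$. So the projection stays proper and its degree is constant. At $R_0$ the degree is $m_\sigma$.
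\end{proof}

\begin{lemma}\label{lem:average}
For each fixed smooth $\chi$ with compact support, $K^{-n}\overline N_{K\xi}(\chi)$ converges, locally uniformly in $\xi$, to a continuous function $\tilde\mu_\xi(\chi)$. We have $\tilde\mu_\xi=\mu_\xi$ for almost every $\xi$. The measure $\mu=\tilde\mu_0$ gives no mass to $\C^n\setminus U$.
\end{lemma}

\begin{proof}
These functions of $\xi$ are bounded by Lemma \ref{lem:count} and equicontinuous by \eqref{eq:holder}. Combine \eqref{eq:integral}, \eqref{eq:error} and Lemma \ref{lem:trop}, using \eqref{eq:proj} for dominated convergence in $u$. The integral against $\psi\in C_c(\R^m)$ then tends to
\[
\sum_\sigma\frac{m_\sigma}{(2\pi)^n}\int_{\C^n}\chi(u)\,|\det(\nu_\sigma dQ(u))|^2\int_\sigma\psi(v-\Real Q(u))\,dv\,|du|^2 .
\]
The change of variables $\nu_\sigma Q(u)=-\nu_\sigma\xi+iy$ turns this into $\int\psi(\xi)\mu_\xi(\chi)\,d\xi$. The first two claims follow from the Arzel\`a--Ascoli theorem.

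Let $H\subseteq\C^n\setminus U$ be compact. Each $\nu_\sigma Q(H)$ is a compact subset of a proper algebraic set, so it meets $i\R^n$ in a null set. Suppose that $0\le\chi\le1$ is supported within distance $\eta$ of $H$ and that $|\xi|\le\eta$. Only those $y$ for which $iy$ is within $O(\eta)$ of these compact sets contribute to \eqref{eq:mu}, and each contributes a bounded amount. Letting $\eta\to0$ gives $\mu(H)=0$.
\end{proof}

\subsection{Most solutions lie in thin tubes}
For $\gamma\in\mathcal C$ define
\[
D(\gamma)=\min_{\text{frames}}\ \max_i\ \log\frac1{\|\gamma\|_{\alpha_i}}\in[0,\infty].
\]
Translating $\gamma$ by $w$ changes $D$ by at most $C|\Log w|$.

Let $a$ stay in a compact subset of $T$, and put $D_R(u)=D\bigl((aE(u))^{-1}W_u\bigr)$. Let $U_0\subseteq U$ be compact. By \eqref{eq:coeff}, $\min(D_R,K)$ is $CK$-Lipschitz near $U_0$. If $D_R(u)\le s$ with $s\ge1$, then for some frame the $n$ functions $\Real(\alpha_i-\alpha_0)\cdot q$ are within $Cs$ of numbers depending only on $R$ and $a$. Divided by $K$, these functions are uniformly submersive. Hence
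\begin{equation}\label{eq:tube}
\vol\{u\in U_0:\ D_R(u)\le s\}\le C(s/K)^n .
\end{equation}

\begin{lemma}\label{lem:tight}
There is $\kappa>0$ with the following property. For each large $M$ and all large $R$, the mean over $\theta\in\S$ of the number of isolated solutions for $\theta a$ in $U_0\cap\{D_R\ge M\}$ is at most $CK^nM^{-\kappa}$.
\end{lemma}

\begin{proof}
Suppose that $D(\gamma)=\infty$. For each $u$, the linear forms $\beta\cdot dQ(u)$, $\beta\in\Lambda(\gamma)$, then have a common zero $v\ne0$. The invariant vector field $dQ(u)v$ is zero or tangent to $\gamma$. In both cases $\omega_u$ vanishes on $\gamma$.

The function $e^{-D}$ is continuous and semialgebraic on $\mathcal C$, and it vanishes at the fixed points of $T$. By \L ojasiewicz's inequality and the H\"older continuity noted in Section \ref{sec:cycles}, there is $\kappa_0>0$ such that
\begin{equation}\label{eq:decay}
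\int_{\gamma\cap B}|\omega_u|^2\le Ce^{-\kappa_0D(\gamma)}\qquad(\gamma\in\mathcal C),
\end{equation}
where $B$ is the unit ball around the identity of $T$.

Fix a small $c_0>0$. For each dyadic $s$, consider the part of $U_0$ where $s\le c_0\min(D_R,K)<2s$. By \eqref{eq:tube} and the Lipschitz bound, it is covered by $O((K/s)^n)$ balls of radius $s/K$ centered in it. Let $\chi$ be a test function of size $2s$ equal to $1$ on one of these balls.

If $u$ is in the support of $\chi$ and $|\Log\delta(u,w)|\le s$, then $D(w^{-1}W_u)\ge s$, provided $c_0$ is small enough. This part of $W_u$ is covered by $O(s^p)$ unit balls. By \eqref{eq:decay} and \eqref{eq:error}, the integral of $|J|^2$ over the region is therefore at most
\[
Cs^{m+n}(e^{-\kappa_0s}+s^{-1/\rho})\le Cs^{m+n-1/\rho}.
\]
Compare $\overline N_{\Log a}$ with the mean of $\overline N_x$ over $|x|\le\tau s$, where $\tau=s^{-1/(2m\rho)}$. By \eqref{eq:holder} and \eqref{eq:integral},
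\[
\overline N_{\Log a}(\chi)\le Cs^n\tau^{1/2}+C\tau^{-m}s^{n-1/\rho}\le Cs^{n-\kappa},\qquad \kappa=\frac1{4m\rho}.
\]
Now sum over the balls and over the dyadic $s\ge c_0M/2$.
\end{proof}

\section{Proof of Theorem \ref{th:density}}

Let $\gamma_R(u)=(aE(u))^{-1}(W_u,W_u^-)$. This is a pair of cycles, and we evaluate $D$ on its first member. The next lemma says that the phases of $\gamma_R$ are equidistributed in the tubes. Its proof is postponed to Section \ref{sec:weyl}.

\begin{lemma}\label{lem:weyl}
Let $G(u,\gamma)$ be continuous, with compact support in $U\times\{D<\infty\}$. Put $\overline G(u,\gamma)=\int_\S G(u,\theta\gamma)\,d\theta$. Then, uniformly for $a$ in compact sets,
\[
K^n\int(G-\overline G)(u,\gamma_R(u))\,|du|^2\longrightarrow0 .
\]
\end{lemma}

Let $N^\eps_a(\chi)$ be the part of $N_a(\chi)$ that comes from solutions $\eps$-close to $\mathcal V^-$.

\begin{proposition}\label{prop:main}
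Fix admissible data and a smooth $\chi\ge0$ with compact support. Let $R\to\infty$, with $a=a_R$ in a compact subset of $T$. Then
\[
K^{-n}N_a(\chi)\to\mu(\chi),\qquad \lim_{\eps\to0}\limsup_{R\to\infty}K^{-n}N_a^\eps(\chi)=0 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:average}, $K^{-n}\overline N_{\Log a}(\chi)\to\mu(\chi)$. Both claims follow from the two inequalities
\begin{align}
\lim_{\eps\to0}\liminf_{R\to\infty}K^{-n}(N_a-N_a^\eps)(\chi)&\ge\mu(\chi),\label{eq:lower}\\
\limsup_{R\to\infty}K^{-n}N_a(\chi)&\le\mu(\chi).\label{eq:upper}
\end{align}

\emph{The lower bound.} Since $\mu(\C^n\setminus U)=0$, we may assume that $\chi$ is supported in $U$. Fix a smooth $\phi\ge0$, supported in $B_1$ and with integral $1$. Summing over the isolated solutions $u'$ for $a$, put
\[
\ell_R(u,a)=\sum_{u'}\mult(u')\,\phi(K(u'-u)).
\]
By Lemma \ref{lem:count}, $\ell_R\le C$ and
\begin{equation}\label{eq:smooth}
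K^{2n}\int\chi(u)\,\ell_R(u,a)\,|du|^2=N_a(\chi)+O(K^{n-1}).
\end{equation}
The same identity holds for any subset of the isolated solutions.

Let $\mathcal O$ be the set of points $(u,\gamma)$, $\gamma=(\gamma^+,\gamma^-)$, with two properties. First, every $\zeta\in\overline B_1$ with $\exp(dQ(u)\zeta)\in\gamma^+$ is an isolated solution of this condition. Second, $\exp(dQ(u)\overline B_1)$ misses $\gamma^-$. The set $\mathcal O$ is open. The sum $\ell(u,\gamma)$ of $\phi(\zeta)$ over these solutions, with multiplicities, is continuous on $\mathcal O$.

When $u$ moves by $\zeta/K$ with $|\zeta|\le2$, the Chow coordinates of $W_u$ and $W^-_u$ change by factors $1+O(1/K)$. Also $q(u+\zeta/K)-q(u)=dQ(u)\zeta+o(1)$. Suppose that $(u,\gamma_R(u))$ stays in a compact subset of $\mathcal O$. By continuity of intersections,
\begin{equation}\label{eq:local}
\ell_R(u,a)=\ell(u,\gamma_R(u))+o(1)
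\end{equation}
uniformly. Moreover, for some $\eps>0$ depending on the compact set, none of the solutions counted is $\eps$-close to $\mathcal V^-$ once $R$ is large.

Fix a large $M$ and then a small $\eta>0$. By Sard's theorem, for every $(u,\gamma)$ we have $(u,\theta\gamma)\in\mathcal O$ for almost all $\theta$. By Dini's theorem there is $g\in C_c(\mathcal O)$ with $0\le g\le1$ such that $\overline g(u,\gamma)\ge1-\eta$ for all $u\in\operatorname{supp}\chi$ and all $\gamma$. Let $0\le\lambda\le1$ be continuous, equal to $1$ on $[0,M]$ and to $0$ on $[2M,\infty]$. Put $G=\chi\,\lambda(D)\,g\,\ell$. For small $\eps$, \eqref{eq:smooth}, \eqref{eq:local} and \eqref{eq:tube} give
\[
K^{-n}(N_a-N^\eps_a)(\chi)\ge K^n\int G(u,\gamma_R(u))\,|du|^2-o(1).
\]
By Lemma \ref{lem:weyl} we may replace $G$ by $\overline G$. Now apply \eqref{eq:local} to the parameters $\theta a$, and use $\ell_R\le C$ and \eqref{eq:tube} to remove $g$. The right side is at least
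\[
K^n\int\chi\,\lambda(D_R)\int_\S\ell_R(u,\theta a)\,d\theta\,|du|^2-C\eta M^n-o(1).
\]
By Lemma \ref{lem:tight}, removing the factor $\lambda(D_R)$ costs at most $CM^{-\kappa}$. By \eqref{eq:smooth}, the resulting integral tends to $\mu(\chi)$. Letting $\eta\to0$ and then $M\to\infty$ proves \eqref{eq:lower}.

\emph{The upper bound.} We use induction on $n$ for the whole proposition. Fix $j$ and consider the curve $Y$ of Section \ref{sec:curve}. We claim that
\begin{equation}\label{eq:small}
\lim_{\eps\to0}\limsup_{R\to\infty}K^{1-n}A_\eps=0 .
\end{equation}

If $n=1$, then $\mathcal V$ has a single equation. At a point of $Y$ with $|t-1|<1/2$, two of its terms have comparable moduli. Away from the finitely many zeros of the leading coefficients, this means that some $\Real\beta\cdot q$, $\beta\ne0$, is within $O(1)$ of a number depending only on $R$. By admissibility, the area of the set of such $u$ tends to $0$. The slices in \eqref{eq:slice} have boundedly many points, so \eqref{eq:small} holds.

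Let $n\ge2$. Choose unitary coordinates so that, for all $k$ and all $\beta\neq0$, the leading coefficient in $R$ of $d_u(\beta\cdot q)$ is not a multiple of $du_k$. This excludes only countably many directions. Perform the construction of Section \ref{sec:curve} with $R$ as a variable. For almost every $b$, the restriction of $q$ to $\{u_k=b\}$, together with $\widetilde{\mathcal V}^b$ and $\mathcal V^b$, forms admissible data in dimension $n-1$.

As shown there, the number of points of $Y\cap\{u_k=b,\ |t-1|<\eps\}$ is at most a constant times the number of isolated solutions for $\widetilde{\mathcal V}^b$ that are $\eps$-close to $\mathcal V^b$, for a parameter $a'_R$ near $a_R$. Divided by $K^{n-1}$, the former number is bounded uniformly in $b$. By induction, its upper limit in $R$ tends to $0$ with $\eps$. Fatou's lemma and \eqref{eq:slice} give \eqref{eq:small}.

By the trace and Poincar\'e inequalities and Lemma \ref{lem:follow}(2), the means of $h$ on $|t-1|=\eps$ and on $|t|=1$ differ by at most $C_\eps K^{n-1/2}$. Parts (1) and (3) of that lemma, with \eqref{eq:small}, now yield
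\[
N_a(\chi)\le\frac1{2\pi}\int_0^{2\pi}N_{a(e^{i\varphi})}(\chi)\,d\varphi+o(K^n).
\]
This holds for every choice of $a_R$, hence uniformly on compact subsets of $T$. Applying it for $j=1,\dots,m$ gives $N_a(\chi)\le\overline N_{\Log a}(\chi)+o(K^n)$, which is \eqref{eq:upper}.
\end{proof}

We can now prove Theorem \ref{th:density}. Let $z$ be an isolated zero of $f$. The graph of $e^q$ has codimension $m$, so every component of $\{F=0\}$ through $(z,e^{q(z)})$ has dimension exactly $m$. By Theorem \ref{th:tame}, the multiplicities of these zeros are bounded.

A component that does not dominate $\C^n$ lies over a hypersurface $P_0(z)=0$. The zeros it carries remain isolated for the system formed by $P_0$ and $n-1$ generic combinations of the $f_i$. By Theorem \ref{th:main} there are $O(R^{\rho(n-1)})$ of them in $B_R$.

For each dominating component $V_0$ of dimension $m$, substitute $z=Ru$ and apply Proposition \ref{prop:main} with $a=1$. For $\mathcal V^-$ take the intersection of $V_0$ with the other components. The data are admissible, because no $\beta\cdot q$ with $\beta\ne0$ is constant. Solutions lying on $\mathcal V^-$ are negligible. The remaining isolated solutions are isolated zeros of $f$, and their multiplicity as zeros is their multiplicity as solutions times the multiplicity of $V_0$ in $\{F=0\}$. Summing over $V_0$ gives the limit formula, and Lemma \ref{lem:average} identifies $\mu$.

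The limit formula shows that $\mu$ is homogeneous of degree $\rho n$. It therefore gives no mass to spheres, and the last claim follows. \qed

\section{Examples}

\subsection{Sharpness}
The system $\exp(z_i^{\rho_i})=1$, $1\le i\le n$, has at least a constant times $r^{\rho_1+\dots+\rho_n}$ zeros in $B_r$. So the exponent in Theorem \ref{th:main} cannot be lowered.

\subsection{A degenerate member of a family}
Consider
\[
e^{z_1}=z_1,\qquad e^{z_1}-cz_1+e^{z_2}+e^{iz_2}=0 .
\]
For $c\ne1$, the fan $\Sigma$ is the product of a point and a tropical line. The measure $\mu$ is carried by three half-planes, and the number of zeros in $B_R$ is asymptotic to $(2+\sqrt2)R^2/(8\pi)$. For $c=1$, the fan is a straight line and the number is asymptotic to $\sqrt2R^2/(4\pi)$. Half of these zeros accumulate on a half-plane where the other members of the family have density zero. Thus $\mu$ is not determined by the exponents.

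\subsection{Unequal orders}
The system
\[
\sin\pi z_1=0,\qquad \sin(\pi z_1^2+c)+e^{z_2^2}=0
\]
has no zeros for $c=0$. For $c=1$ its number of zeros in $B_R$ has order $R^3$. The two systems have the same exponents and the same fan. So, when the orders differ, these data do not determine a density at the scale $R^{\rho_1+\dots+\rho_n}$.

\section{Proof of Lemma \ref{lem:weyl}}\label{sec:weyl}

We argue along sequences $R\to\infty$, $a=a_R$, and pass to subsequences freely. By \eqref{eq:tube}, the expression in the lemma is at most $C\sup|G|$ when $G$ is supported in a fixed $\S$-invariant compact set. By Fej\'er's theorem we may therefore assume
\[
G(u,\theta\gamma)=\theta^\beta G(u,\gamma)\qquad\text{for some }\beta\ne0 .
\]
Then $\overline G=0$. Up to a constant of modulus one,
\[
G(u,\gamma_R(u))=e^{-i\Imag\beta\cdot q}\,H(u),\qquad H(u)=G\bigl(u,\ |aE(u)|^{-1}(W_u,W_u^-)\bigr),
\]
where the modulus is taken coordinatewise.

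Using an $\S$-invariant partition of unity, we may also assume two things about the support of $G$. The point $u$ lies in a small ball, and the weights of one frame have $\|\gamma^+\|_{\alpha_i}$ bounded below. On this ball, the functions
\[
x_k+iy_k=K^{-1}(\alpha_k-\alpha_0)\cdot q,\qquad 1\le k\le n,
\]
are holomorphic coordinates, and they converge to a coordinate system as $R\to\infty$. The integrand is supported where $|x-x_R|\le C/K$, for some point $x_R$, and we may assume that $x_R$ converges. It thus suffices to show that the integral in $y$ tends to $0$, uniformly for such $x$. We absorb the Jacobian into $H$.

By admissibility, $d(\beta\cdot q)=R^e(\vartheta+o(1))$ with $e\ge1$ and $\vartheta$ a nonzero holomorphic form. Some coefficient of $\vartheta$ in the limit coordinates, say the $k$-th, is not identically zero. It is then nonzero almost everywhere on the totally real limit plane. Write $\partial=\partial/\partial y_k$. It follows that
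\begin{equation}\label{eq:fast}
\vol_n\{y:\ |\partial(\beta\cdot q)|\le2R^{1/2}\}\longrightarrow0 .
\end{equation}

Fix $\eta>0$ and integrate first along segments in the direction $y_k$. In $u$-space these are semialgebraic arcs of bounded complexity. By \eqref{eq:coeff}, up to an error $o(1)$, the function $H$ is a uniformly continuous function of $u$ and of finitely many quantities
\[
\arctan\bigl(\Real(\alpha-\alpha')\cdot q+b_R\bigr),
\]
where $\alpha,\alpha'$ are weights and the $b_R$ are constants. Each of these quantities has boundedly many intervals of monotonicity on a segment. So each segment splits into $O_\eta(1)$ intervals on which $H$ varies by at most $\eta$, and on which both $\Real\beta\cdot q$ and $\partial\Imag\beta\cdot q$ are monotone. The intervals on which $|H|\le2\eta$ somewhere contribute $O(\eta)$ in total.

Consider one of the other intervals. If $\beta\notin\Lambda(\gamma)$, then some $\theta\in\S$ fixes $\gamma$ and has $\theta^\beta\ne1$, so $G(u,\gamma)=0$. By compactness, wherever $|G|$ is bounded below, $\beta$ is an integer combination of differences of weights for which $\|\gamma\|_\alpha$ is bounded below. By \eqref{eq:coeff}, $\Real\beta\cdot q$ is then within $O_\eta(1)$ of one of finitely many numbers depending only on $R$. Hence its total variation on our interval is $O_\eta(1)$.

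It follows that $|\partial\Real\beta\cdot q|\le R^{1/2}$ outside a set of length $O_\eta(R^{-1/2})$. With \eqref{eq:fast}, this shows that the points of these intervals where $|\partial\Imag\beta\cdot q|<R^{1/2}$ have total volume $o(1)$. On the remaining subintervals we replace $H$ by a constant, at total cost $O(\eta)$. The phase there has a monotone derivative of modulus at least $R^{1/2}$, so one integration by parts bounds each integral by $O(R^{-1/2})$. The whole integral is thus $O(\eta)+o(1)$. Since $\eta$ is arbitrary, the lemma follows. \qed

\begin{thebibliography}{99}
\bibitem{Ba} F. Babaee, \emph{Dynamical tropicalisation}, arXiv:2112.09112.
\bibitem{BTY} C. A. Berenstein, B. A. Taylor and A. Yger, \emph{Sur les syst\`emes d'\'equations diff\'erence-diff\'erentielles}, Ann. Inst. Fourier 33 (1983), 109--130.
\bibitem{BY86} C. A. Berenstein and A. Yger, \emph{Ideals generated by exponential-polynomials}, Adv. Math. 60 (1986), 1--80.
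\bibitem{BY95} C. A. Berenstein and A. Yger, \emph{Exponential polynomials and $\mathcal D$-modules}, Compositio Math. 95 (1995).
\bibitem{BPPSS} L. Buhovsky, I. Polterovich, L. Polterovich, E. Shelukhin and V. Stojisavljevi\'c, \emph{Persistent transcendental B\'ezout theorems}, arXiv:2307.02937.
\bibitem{Ca} J. A. Carlson, \emph{A moving lemma for the transcendental Bezout problem}, Ann. of Math. 103 (1976).
\bibitem{Ch} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.
\bibitem{CS} M. Cornalba and B. Shiffman, \emph{A counterexample to the ``transcendental Bezout problem''}, Ann. of Math. 96 (1972), 402--406.
\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.
\bibitem{DHL} A. Ducros, E. Hrushovski and F. Loeser, \emph{Non-archimedean integrals as limits of complex integrals}, arXiv:1912.09162.
\bibitem{Ga} F. Gallinaro, \emph{Exponential sums equations and tropical geometry}, Selecta Math. 29 (2023).
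\bibitem{GKZ} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem{KSZ} M. M. Kapranov, B. Sturmfels and A. V. Zelevinsky, \emph{Chow polytopes and general resultants}, Duke Math. J. 67 (1992), 189--218.
\bibitem{Ka81} B. Kazarnovskii, \emph{On zeros of exponential sums}, Soviet Math. Dokl. 23 (1981).
\bibitem{Ka23} B. Kazarnovskii, \emph{On common zeros of entire functions of exponential growth}, arXiv:2312.05999.
\bibitem{Ka24} B. Kazarnovskii, \emph{On the exponential algebraic geometry}, arXiv:2406.17203.
\bibitem{Kh} A. G. Khovanskii, \emph{Fewnomials}, Amer. Math. Soc., 1991.
\bibitem{KY} A. Khovanskii and S. Yakovenko, \emph{Generalized Rolle theorem in $\R^n$ and $\C$}, J. Dynam. Control Systems 2 (1996).
\bibitem{LT} B. Q. Li and B. A. Taylor, \emph{On the B\'ezout problem and area of interpolating varieties in $\C^n$}, Amer. J. Math. 118 (1996).
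\bibitem{MS} D. Maclagan and B. Sturmfels, \emph{Introduction to tropical geometry}, Amer. Math. Soc., 2015.
\bibitem{Po} G. P\'olya, \emph{Geometrisches \"uber die Verteilung der Nullstellen gewisser ganzer transzendenter Funktionen}, Sitzungsber. Bayer. Akad. Wiss. (1920).
\bibitem{St} N. Steinmetz, \emph{Zur Wertverteilung von Exponentialpolynomen}, Manuscripta Math. 26 (1978).
\bibitem{Vo} M. Voorhoeve, \emph{On the oscillation of exponential polynomials}, Math. Z. 151 (1976).
\end{thebibliography}

\end{document}
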